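\documentclass[10pt,notitlepage]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{thm}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb CP}
\newcommand{\can}{\mathrm{can}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ov}{\overline}

\begin{document}
\title{On the ring structure of $A(*)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the multiplication in the topological cyclic homology of a point at every prime, and with it the ring $\pi_*A(*)$ at odd primes, in terms of cap products on $\CP^\infty_{-1}$ and products in $K_*(\Z)$. We deduce that Waldhausen's splitting of $A(*)$ is not a square-zero extension at any prime, and that the ideal $\pi_*Wh^{Diff}(*)$ is not nilpotent.
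\end{abstract}

\tableofcontents

\section{Introduction/Statement of results}

Waldhausen's $K$-theory of a point, $A(*)=K(\Sp)$, is a commutative ring spectrum, augmented by the trace $A(*)\to THH(\Sp)=\Sp$. The fibre of the augmentation is the smooth Whitehead spectrum (\cite{w}, \cite{wjr}), so that
\[
K_*(\Sp)=\pi_*\Sp\oplus W_*,\qquad W_*:=\pi_*Wh^{Diff}(*),
\]
with $W_*$ an ideal. The groups $W_n$ are finitely generated \cite{dw}. They have rank one for $n=4k+1$ with $k>0$, and are finite otherwise. Their additive structure is described by the following result (\cite{bhm}, \cite{r1}, \cite{r2}, and finally \cite[\S1]{bm2}), in which $TC$ is completed at a prime $p$.

\begin{thm}[B\"okstedt--Hsiang--Madsen, Rognes, Blumberg--Mandell]
There is an equivalence $TC(\Sp)\simeq\Sp\vee\Sigma\CP^\infty_{-1}$. For $p$ odd, the cyclotomic trace and linearization induce an isomorphism
\begin{equation}\label{eq:BM}
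K_*(\Sp)\otimes\Z_p\;\cong\;TC_*(\Sp)\times_{TC_*(\Z)}\bigl(K_*(\Z)\otimes\Z_p\bigr).
\end{equation}
If $p$ is also regular, then $K_*(\Sp)\otimes\Z_p\to TC_*(\Sp)$ is injective.
\end{thm}

The multiplicative counterpart of this theorem has been missing. Bergsaker and Rognes \cite{br} computed the Dyer--Lashof operations in the mod $2$ homology of $TC(\Sp)$. Blumberg and Mandell, who observe in \cite{bm1} that ``almost nothing is known about the multiplicative structure'', proved there that the elements of positive degree in $K_*(\Sp)$ and $TC_*(\Sp)$ are nilpotent. In this paper we compute the product.

The stable cohomotopy ring $R_*=\pi^{-*}(\CP^\infty_+)$ acts on the homotopy of the Thom spectrum $\Sigma\CP^\infty_{-1}$ by cap product. It has an endomorphism $\psi$, induced by the $p$th power map of the group $\CP^\infty$. Given $x\in\pi_n\Sigma\CP^\infty_{-1}$, write $\bar x$ for its image in $\pi^s_{n-1}(\CP^\infty_+)$, and $N\bar x\in R_n$ for the composite
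\begin{equation}\label{eq:N}
\Sigma^n\CP^\infty_+\xrightarrow{\ \bar x\wedge1\ }\Sigma(\CP^\infty\times\CP^\infty)_+
\xrightarrow{\ (g,h)\mapsto gh^{-1}\ }\Sigma\CP^\infty_+\xrightarrow{\ t\ }\Sp ,
\end{equation}
where $t$ is the circle transfer. After $p$-completion the series $\rho(x)=\sum_{i\ge0}\psi^i(N\bar x)$ converges in $R_n$.

\begin{thmA}
For every prime $p$ there is an equivalence between the augmentation ideal of $TC(\Sp)$ and $\Sigma\CP^\infty_{-1}$ under which the multiplication is given by
\[
x\cdot y\;=\;\rho(x)\cap y\;+\;(-1)^{|x||y|}\,\psi\rho(y)\cap x .
\]
\end{thmA}

The maps in (\ref{eq:BM}) are ring homomorphisms. Theorem A therefore determines the ring $K_*(\Sp)\otimes\Z_p$ for odd $p$ in the same sense in which its additive structure is known: in terms of the stable homotopy theory of projective space and the $K$-theory of $\Z$. For the products in the latter, which are cup products in Galois cohomology, see \cite{ms}.

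The formula can be evaluated. Let $w_k\in W_{4k+1}$ be any element which generates modulo torsion; we refer to the $w_k$ as Borel classes. A product of two of them lies in a finite group.

\begin{thmB}
Let $r\ge1$. For $p$ odd put $k=(p-1)/2$ and $l=(p^r-1)k$. For $p=2$ put $k=1$ and $l=2^{r+4}-1$. Then the order of $w_kw_l$ is divisible by $p^r$.

If $p$ is odd and regular, the lowest degree in which $W_*\otimes\Z_p$ contains a non-zero product of two of its elements is $2p^2-2p+2$, the degree of the case $r=1$.
\end{thmB}

For example, $w_1w_2\ne0$ in $K_{14}(\Sp)$. In particular, Waldhausen's splitting fails to be a square-zero extension at every prime, already on homotopy groups. Torsion classes give longer products.

\begin{thmC}
For each prime $p\ge5$ there is a $p$-torsion class $y\in W_{2p^2-4p-2}$ with $y^{p-2}\neq0$. Thus the nil ideal $W_*$ is not nilpotent, and there is no bound on the order of nilpotence of its elements.
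\end{thmC}

The paper is arranged as follows. Section 2 recalls the description of $TC(\Sp)$ due to Nikolaus and Scholze \cite{ns}, the facts we need about the circle transfer, and criteria for lifting classes from $TC_*(\Sp)$ to $K_*(\Sp)$. In section 3.1 we show that the projection $TC(\Sp)\to\Sigma\CP^\infty_{-1}$ can be chosen to be a twisted derivation, which proves Theorem A. Section 3.2 evaluates the formula on Borel classes, where it reduces to a statement about Bernoulli numbers. Section 3.3 proves Theorem C, and section 3.4 completes the proof of Theorem B.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Background}

We fix a prime $p$, and write $\nu$ for the $p$-adic valuation. Spectra are implicitly $p$-completed, and pointed spaces are identified with their suspension spectra. The circle group is $\T$, its standard representation is $L$, and $P=B\T=\CP^\infty$ has skeleta $P(n)=\CP^n$. For $k\in\Z$ we let $[k]:P\to P$ be a based cellular representative of the $k$th power map.

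\subsection{Topological cyclic homology of a point}

For a spectrum $Y$ with $\T$-action there is a natural cofibre sequence
\[
\Sigma Y_{h\T}\xrightarrow{N}Y^{h\T}\xrightarrow{\can}Y^{t\T}
\]
(\cite{kl}, \cite[\S I.4]{ns}). The ring spectrum $R=\Sp^{h\T}=F(P_+,\Sp)$ acts on every $Y$, and hence on the whole sequence. Its action on homotopy orbits is the cap product. The construction of $N$ uses a trivialization of the dualizing spectrum of $P$, a local system with fibre $S^1$. This local system is equivariant for the translation action of $P$ on itself, whose homotopy quotient is a point. We may therefore take the trivialization to be translation invariant, and we do so.

Let $R'=\Sp^{t\T}$. Let $\epsilon:R\to\Sp$ be restriction to the basepoint, with fibre $\ov R=F(P,\Sp)$, and put $t=\epsilon N:\Sigma P_+\to\Sp$. Define an $R$-module by
\[
I:=\operatorname{fibre}\bigl((\can,\epsilon):R\to R'\times\Sp\bigr)
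=\operatorname{fibre}(t:\Sigma P_+\to\Sp).
\]

\begin{lemma}\label{lem:norm}
\begin{enumerate}
\item As an $R$-module over $\Sigma P_+$, $I$ is equivalent to $\Sigma\CP^\infty_{-1}$. Up to sign, $t$ is the circle transfer, that is, the connecting map of $S^{-2}\to\CP^\infty_{-1}\to P_+$.
\item The map $N:\Sigma P_+\to R$ is given on homotopy groups by (\ref{eq:N}).
\end{enumerate}
\end{lemma}

\begin{proof}
Apply the norm sequence to the fibre sequence $S^{-L}\to\Sp\to F(\T_+,\Sp)$. The last term has homotopy fixed points $\Sp$ and trivial Tate spectrum. So $t$ is identified with the map $\Sigma\Sp_{h\T}\to\Sigma F(\T_+,\Sp)_{h\T}$, whose fibre is $\Sigma(S^{-L})_{h\T}=\Sigma\CP^\infty_{-1}$. These identifications exist before completion, so the only ambiguity in $t$ is a sign. This proves 1).

By our choice of trivialization, $N:\Sigma P_+\to F(P_+,\Sp)$ is equivariant for translations. Its target is coinduced, so $N$ is recovered from $\epsilon N=t$ and the action on the source. This is the formula (\ref{eq:N}).
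\end{proof}

Let $\psi=[p]^*:R\to R$. This is a map of $E_\infty$-rings, and $\epsilon\psi\simeq\epsilon$ since $[p]$ is based. The Frobenius of the cyclotomic spectrum $\Sp$ is the composite $\Sp\to\Sp^{hC_p}\to\Sp^{tC_p}$, which induces $\can\circ\psi$ on homotopy fixed points. By \cite[Corollary 1.5, Lemma II.4.2 and \S IV.2]{ns} there is thus an equalizer diagram of $E_\infty$-rings
\begin{equation}\label{eq:eq}
TC(\Sp)\xrightarrow{\ \rho\ }R\rightrightarrows R',
\end{equation}
the parallel arrows being $\can$ and $\can\circ\psi$. We will see that this map $\rho$ agrees with the series of the introduction. The augmentation of $TC(\Sp)$ is $\epsilon\rho$, and we denote its fibre by $\widetilde{TC}$.

\begin{lemma}\label{lem:psi}
The map $1-\psi$ is an automorphism of $\pi_*\ov R$, with inverse $\sum_{i\ge0}\psi^i$.
\end{lemma}

\begin{proof}
The groups $\pi_dF(P(n),\Sp)$ are finitely generated over $\Z_p$, so $\pi_d\ov R$ is their inverse limit. The map $[p]$ has degree $p^k$ on the $2k$-cell. Hence $\prod_{k=1}^n(\psi-p^k)$ vanishes on $\pi_dF(P(n),\Sp)$, and $\psi^n$ is divisible by $p$ there.
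\end{proof}

\subsection{The circle transfer}

Let $X\in\pi_2(P_+)$ be the class of the bottom cell of $P$, and $X^n$ its Pontryagin powers. Then $X^n$ generates $\pi_{2n}(P_+)$ modulo torsion \cite{mo}. The diagonal of $P$ and the maps $[k]$ are $H$-maps, and they send $X$ to $X\times1+1\times X$ and to $kX$ respectively. So for $f\in R_*$,
\begin{equation}\label{eq:cap}
f\cap X^b=\sum_k\binom bk\langle f,X^k\rangle X^{b-k},
\qquad \langle\psi f,X^k\rangle=p^k\langle f,X^k\rangle ,
\end{equation}
where $\langle\ ,\ \rangle$ is the Kronecker pairing, with values in $\pi_*\Sp$. Put
\[
\mu_n=t(X^n)\in\pi_{2n+1}\Sp ,
\]
and let $e:\pi_{2n+1}\Sp\to\Q_p/\Z_p$ be the complex $e$-invariant. The next lemma is classical; for 2) see \cite{mi}.

\begin{lemma}\label{lem:mu}
\begin{enumerate}
\item If $n$ is even, then $2\mu_n=0$.
\item $e(\mu_n)=\pm B_{n+1}/(n+1)$, where $u/(e^u-1)=\sum B_ku^k/k!$.
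\end{enumerate}
\end{lemma}

\begin{proof}
Complex conjugation acts on the sequence $S^{-2}\to\CP^\infty_{-1}\to P_+$, by $-1$ on the left and by $[-1]$ on the right. Hence $\mu_n=(-1)^{n+1}\mu_n$. For 2), the $K$-theory Thom class of $-L$ has Chern character
\[
\frac1{e^u-1}=u^{-1}+\sum_{n\ge0}\frac{B_{n+1}}{n+1}\,\frac{u^n}{n!},
\]
and $u^n/n!$ takes the value $1$ on the Hurewicz image of $X^n$.
\end{proof}

By the theorem of von Staudt and Clausen, $\nu(B_k)\ge-1$ for even $k>0$, with equality exactly when $p-1$ divides $k$.

For $p$ odd, put $q=2p-2$. We will use the following facts about the stable stems, due to Toda (see \cite[Chapter 4]{ra}).
\begin{itemize}
\item In the range $0<n\le pq+2$, the group $\pi_n\Sp$ is zero with these exceptions. For $n=iq-1$ with $1\le i\le p$, it is cyclic of order $p^{1+\nu(i)}$ and $e$ is injective on it. For $n=pq-2$ it is $\Z/p$, generated by $\beta_1$. For $p=3$ and $n=13$ it is generated by $\alpha_1\beta_1$.
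\item The generator $\alpha_1\in\pi_{q-1}\Sp$ is detected by the Steenrod operation $\mathcal P^1$. For $1<i<p$ the group $\pi_{iq-1}\Sp$ has a generator $\alpha_i\in\langle\alpha_{i-1},p,\alpha_1\rangle$.
\item In the Adams spectral sequence $\beta_1$ is detected by $b_0\in\Ext^2$, which restricts non-trivially to the subalgebra generated by $\mathcal P^1$.
\item $\alpha_1\beta_1^k\ne0$ for $0\le k<p$.
\end{itemize}

\subsection{Lifting along the cyclotomic trace}

The cyclotomic trace $K(\Sp)\to TC(\Sp)$ is a map of ring spectra \cite{bgt}, compatible with the augmentations. So any lift of a class in $\pi_*\widetilde{TC}$ lies in $W_*\otimes\Z_p$.

\begin{lemma}\label{lem:lift}
Let $x\in TC_n(\Sp)$.
\begin{enumerate}
\item If $p$ is odd and $n=2a+1$, with $a$ a positive multiple of $p-1$, then $x$ lifts to $K_n(\Sp)\otimes\Z_p$.
\item If $p$ is odd and $n>0$ is even and not divisible by $q$, then $x$ lifts.
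\item If $p=2$ and $n=4k+1$ with $k>0$, then $2x$ lifts.
\end{enumerate}
\end{lemma}

\begin{proof}
By Dundas' theorem \cite{du}, $K(\Sp)$ is the homotopy pullback of $TC(\Sp)$ and $K(\Z)$ over $TC(\Z)$. For 1) and 2) it is therefore enough that $K_n(\Z)\otimes\Z_p\to TC_n(\Z)$ be onto.

In case 2) the target is zero, because the connective cover of $TC(\Z)$ is $j\vee\Sigma j\vee\Sigma^3ku$, with $j$ the connective image of $J$ spectrum (see \cite[\S2]{bm2}).

In case 1), the affirmed Quillen--Lichtenbaum conjecture and \cite{hm} identify the map with the restriction
\[
H^1(\Z[1/p];\Z_p(a+1))\to H^1(\Q_p;\Z_p(a+1))
\]
(compare \cite{bm3}). By Tate--Poitou duality its cokernel embeds in the Pontryagin dual of $H^1(\Z[1/p];U)$, where $U=\Q_p/\Z_p(-a)$. The $p$-torsion $U[p]$ is the trivial module $\F_p$, so in the cohomology of $\Z[1/p]$ there is an exact sequence
\[
0\to H^0(U)/p\to H^1(\F_p)\to H^1(U)[p]\to0 .
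\]
The middle group has order $p$ by the Kronecker--Weber theorem. So does the first, as $H^0(U)$ is finite, cyclic and non-zero. Hence $H^1(U)=0$.

For 3) we use \cite[Theorem 3.13]{r1}. At $p=2$ the fibre $F$ of the trace is the fibre of a map $\Sigma^{-2}ku\to\Sigma^4ko$ whose $K(1)$-localization is, up to Bott isomorphisms, the map $\Psi^3-1:KU\to KU$ followed by realification. Here $\Psi^3$ is the Adams operation. This map is injective on $\pi_{4k}$ for $k>0$. So $\pi_{4k}F$ is a quotient of $\pi_{4k-3}ko$, which has order at most $2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The product}

\subsection{A Leibniz rule}

The square in the next proposition is a form of the one used in \cite[\S5]{bhm} and \cite[\S IV.3]{ns} to find the homotopy type of $TC(\Sp)$. We derive it from a diagram of ring spectra, and this is what gives control of products. As usual, right and left actions of $R_*$ are related by the Koszul sign.

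\begin{proposition}\label{prop:leibniz}
There is a homotopy cartesian square of spectra
\[
\begin{array}{ccc}
TC(\Sp)&\xrightarrow{\ \ \delta\ \ }&I\\[2pt]
{\scriptstyle\rho}\big\downarrow&&\big\downarrow\\[2pt]
R&\xrightarrow{\ 1-\psi\ }&\ov R
\end{array}
\]
in which the right-hand map is $x\mapsto N\bar x$, and such that for all $x,y\in TC_*(\Sp)$,
\[
\delta(xy)=\rho(x)\cdot\delta(y)+\delta(x)\cdot\psi\rho(y).
\]
\end{proposition}

\begin{proof}
Form the pullback of $E_\infty$-rings
\[
\Lambda=R\times_{R'\times\Sp}R,
\]
using $(\can,\epsilon)$ on both sides. Let $\pi_1,\pi_2:\Lambda\to R$ be the projections and $\Delta:R\to\Lambda$ the diagonal. The defining square is a pullback of $\Lambda$-modules. So the fibre of $\pi_2$ is $I$, with $\Lambda$ acting through $\pi_1$. Since $\Delta$ splits $\pi_2$, we have $\Lambda\simeq R\vee I$, and
\begin{equation}\label{eq:ideal}
\lambda\cdot z=\pi_1(\lambda)\cdot z\qquad(\lambda\in\pi_*\Lambda,\ z\in\pi_*I).
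\end{equation}

The homotopy $\epsilon\psi\simeq\epsilon$ gives a ring map $(1,\psi):R\to R\times_\Sp R$. Now $\Lambda$ is the pullback of the diagonal $R'\to R'\times R'$ to $R\times_\Sp R$. By (\ref{eq:eq}), its further pullback along $(1,\psi)$ is $TC(\Sp)$. We obtain the left-hand square below, a cartesian square of $E_\infty$-rings with $\pi_1g=\rho$ and $\pi_2g=\psi\rho$:
\[
\begin{array}{ccccc}
TC(\Sp)&\xrightarrow{\ \ g\ \ }&\Lambda&\longrightarrow&I\\[2pt]
{\scriptstyle\rho}\big\downarrow&&\big\downarrow&&\big\downarrow\\[2pt]
R&\xrightarrow{(1,\psi)}&R\times_\Sp R&\longrightarrow&\ov R .
\end{array}
\]
In the right-hand square the horizontal maps collapse the diagonal summand $R$; the lower one is $(f,f')\mapsto f-f'$. They have the same fibre, so this square is cartesian as well. Let $\delta$ be the composite of the top row. The outer rectangle is the required square.

By construction $g(x)=\Delta\psi\rho(x)+\delta(x)$. Using (\ref{eq:ideal}) twice,
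\begin{align*}
g(xy)&=g(x)\cdot\Delta\psi\rho(y)+g(x)\cdot\delta(y)\\
&=\Delta\psi\rho(xy)+\delta(x)\cdot\psi\rho(y)+\rho(x)\cdot\delta(y).
\end{align*}
The component in $I$ is the stated formula.
\end{proof}

We may now prove Theorem A. Restricting the square to $\ov R\to R$ replaces $TC(\Sp)$ by $\widetilde{TC}$. By Lemma \ref{lem:psi} the bottom map becomes an equivalence, so $\delta:\widetilde{TC}\to I$ is one too. If we use it to identify the two spectra, then $(1-\psi)\rho(x)=N\bar x$, that is, $\rho(x)=\sum\psi^i(N\bar x)$. By Lemma \ref{lem:norm} the formula of Proposition \ref{prop:leibniz} is then that of Theorem A. \qed

\medskip
From now on we identify $\widetilde{TC}$ with $I$. The map $I\to\Sigma P_+$ is $R$-linear, so up to an overall sign
\begin{equation}\label{eq:bar}
\ov{xy}=\rho(x)\cap\bar y\pm\psi\rho(y)\cap\bar x .
\end{equation}
The relative sign is $-$ when both degrees are odd, and $+$ when both are even. Note that $\ov{xy}$ depends only on $\bar x$ and $\bar y$.

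\subsection{Computing the product on Borel classes}

Put $c=1$ for $p$ odd and $c=2$ for $p=2$. For even $a>0$ we have $t(cX^a)=0$ by Lemma \ref{lem:mu}, so we may choose $x_a\in\pi_{2a+1}I$ with $\bar x_a=cX^a$.

\begin{proposition}\label{prop:borel}
Let $a,b>0$ be even, and $n=a+b$. Then in $\pi_{2n+1}(P_+)$,
\[
\ov{x_ax_b}=\pm c^2\sum_{i\ \mathrm{odd}}\lambda_i\,\mu_{n-i}X^i,
\qquad
\lambda_i=\binom bi\frac1{1-p^{b-i}}-\binom ai\frac{p^{a-i}}{1-p^{a-i}}\in\Z_p ,
\]
where the sum is over $0<i<\max(a,b)$.
\end{proposition}

\begin{proof}
Evaluate the equation $(1-\psi)\rho(x_a)=N(cX^a)$ on $X^k$. By (\ref{eq:N}) and (\ref{eq:cap}),
\[
(1-p^k)\,\langle\rho(x_a),X^k\rangle=(-1)^kc\,\mu_{a+k}.
\]
So $\langle\rho(x_a),X^k\rangle=-c\mu_{a+k}/(1-p^k)$ for $k$ odd. The pairing vanishes for even $k>0$ by Lemma \ref{lem:mu}, and for $k=0$ because $\epsilon\rho(x_a)=0$. Now substitute in (\ref{eq:bar}) and expand by (\ref{eq:cap}), with $k=b-i$ in the first term and $k=a-i$ in the second.
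\end{proof}

To detect this class we use a variant of the $e$-invariant. Fix $m>0$ and consider
\[
\theta=L^p-p^mL:P_+\to KU .
\]
The line bundle $L^k$ is a map of ring spectra which sends $X$ to $k$ times the Bott class. Hence $\theta$ sends $X^i$ to $p^i-p^m$ times the generator of $\pi_{2i}KU$. In particular it annihilates the first term of the exact sequence
\[
\pi_{2m}(P_+)[1/p]\to\pi_{2m}(P_+;\Z/p^\infty)\to\pi_{2m-1}(P_+)\to0
\]
(coefficients are introduced by the uncompleted smash product). So $\theta$ induces a homomorphism
\[
E:\pi_{2m-1}(P_+)\to\pi_{2m}(KU;\Z/p^\infty)=\Q_p/\Z_p .
\]
The same construction, applied to the unit $\Sp\to KU$, defines $e$. Therefore
\begin{equation}\label{eq:E}
E(\mu X^i)=\pm(p^i-p^m)\,e(\mu)\qquad\text{for }\mu\in\pi_{2(m-i)-1}\Sp,\ \ 0\le i<m.
\end{equation}

\begin{lemma}\label{lem:torsion}
If $x,y\in\pi_*I$ have positive odd degree and one of them is torsion, then $E(\ov{xy})=0$.
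\end{lemma}

\begin{proof}
By graded commutativity we may assume that $x$ is torsion. It is then the Bockstein of a class $\tilde x$ with $\Z/p^\infty$ coefficients. Up to sign, $E(\ov{xy})$ is the image of $\tilde x$ under
\[
\Sigma^{|y|}I\xrightarrow{\ \cdot y\ }I\to\Sigma P_+\xrightarrow{\ \theta\ }\Sigma KU .
\]
This composite is null, since $\CP^\infty_{-1}$ has no $K$-theory in odd degrees.
\end{proof}

We can now prove the first part of Theorem B. Put $a=2k$ and $b=2l$. Then
\[
n=a+b=(p-1)p^h,
\]
where $h=r$ for $p$ odd and $h=r+5$ for $p=2$. Take $m=n+1$. Proposition \ref{prop:borel}, Lemma \ref{lem:mu} and (\ref{eq:E}) give
\begin{equation}\label{eq:sum}
E(\ov{x_ax_b})=c^2\sum_{i\ \mathrm{odd}}\pm\,\lambda_i\,(p^i-p^{n+1})\,\frac{B_{n+1-i}}{n+1-i}\pmod{\Z_p}.
\end{equation}

Suppose that $i\ge3$. If $\nu(i-1)<h$, then $\nu(n+1-i)=\nu(i-1)$. Otherwise $\nu(n+1-i)\le h\le\nu(i-1)$, since $0<n+1-i<p^{h+1}$. In both cases the $i$th summand has valuation at least $i-1-\nu(i-1)\ge0$, and contributes nothing.

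The summand with $i=1$ has valuation $\nu(\lambda_1)+1-(1+h)=\nu(\lambda_1)-h$. For $p$ odd, $\lambda_1\equiv b\not\equiv0\pmod p$. So (\ref{eq:sum}) has order $p^r$, and by Lemma \ref{lem:lift} both $x_a$ and $x_b$ lift to $W_*\otimes\Z_p$. For $p=2$, the number $\lambda_1=b/(1-2^{b-1})+4$ has valuation $1$. So (\ref{eq:sum}) has order $2^{h-3}$. In this case $2x_a$ and $2x_b$ lift, and the invariant of their product has order $2^{h-5}=2^r$.

Thus in either case the $\Z_p$-bilinear pairing
\[
(W_{4k+1}\otimes\Z_p)\times(W_{4l+1}\otimes\Z_p)\to\Q_p/\Z_p ,
\]
given by applying $E$ to the trace of the product, takes a value of order $p^r$. By Lemma \ref{lem:torsion}, each of its values is a multiple of the value on $(w_k,w_l)$. Hence $p^r$ divides the order of $w_kw_l$. \qed

\subsection{Computing powers of torsion classes}

In this section and the next, $p$ is odd. The case $s=p-2$ of the following proposition is the known fact that $\beta_1$ lies in the image of the circle transfer (compare \cite{kn} and \cite[\S4]{r2}).

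\begin{proposition}\label{prop:beta}
Let $s,k\ge0$ with $s+k=p-2$, and put $d=2ps+q$. There is a class $z_s\in\pi_{d-1}(P(ps)_+)$ which projects to $\alpha_1$ on the top cell. The restriction of $Nz_s$ to $\Sigma^dP(pk)_+$ is essential. It is the collapse onto the top cell followed by a non-zero multiple of $\beta_1$.
\end{proposition}

\begin{proof}
The obstruction to the existence of $z_s$ lies in $\pi_{d-2}(P(ps-1)_+)$. This group is built from positive even stems of degree at most $d-2\le pq-4$, so it is zero.

Let $f$ be the restriction of $Nz_s$ to $\Sigma^dP(pk)_+$. The cells of its source have positive even dimension, and the top one has dimension $d+2pk=pq-2$. So $f$ factors through a multiple of $\beta_1$ on the top cell, and it remains to show that $f$ is essential.

By (\ref{eq:N}), $f$ is the composite of $z_s\wedge1$, the difference map of $P$, and $t$. The first and last of these are zero in mod $p$ cohomology, and so define classes in $\Ext^1$ over the Steenrod algebra. In the Adams spectral sequence $f$ is represented by the resulting Yoneda product in $\Ext^2$ \cite{moss}. A differential hitting this product would have to start in filtration $0$, where the relevant group vanishes because $H^0(\Sigma^{d+1}P(pk)_+)=0$. So it suffices to prove that the Yoneda product is non-zero.

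We do this after restricting to the subalgebra $\mathcal B=\F_p[D]/(D^p)$ generated by the primitive element $D=\mathcal P^1$. We suppress internal degrees. The periodic resolution of $\F_p$ gives, for a $\mathcal B$-module $V$,
\[
\Ext^1_{\mathcal B}(\F_p,V)=\ker D^{p-1}/\operatorname{im}D,\qquad
\Ext^2_{\mathcal B}(\F_p,V)=\ker D/\operatorname{im}D^{p-1}.
\]
The connecting map from $\Ext^1$ to $\Ext^2$ is computed by lifting a representative and applying $D^{p-1}$.

The extension defined by $t$ is
\[
0\to\F_p[u]\to u^{-1}\F_p[u]\to\F_p\to0,\qquad Du^i=iu^{i+p-1}.
\]
Its class is represented by $Du^{-1}=-u^{p-2}$. The difference map carries this to
\[
-(u-v)^{p-2}\in\F_p[u]/(u^{ps+1})\otimes V,\qquad
V=H^*(P(pk)_+)=\F_p[v]/(v^{pk+1}).
\]
The cohomology of the cofibre of $z_s$ has basis $1,u,\dots,u^{ps},\omega$, where $\omega=Du^{ps}$. The extension defined by $z_s\wedge1$ is obtained from it by tensoring with $V$. Up to sign, the Yoneda product is therefore represented by the coefficient of $\omega$ in $D^{p-1}\bigl((u-v)^{p-2}\bigr)$.

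Expand this by the binomial and Leibniz formulas. For degree reasons, $D^ju^i$ can be a non-zero multiple of $\omega$ only if $i+j(p-1)=ps+p-1$. As $0\le i\le p-2$, this forces $i=s$ and $j=s+1$. We have $D^{s+1}u^s=s!\,\omega$ and $D^kv^k=k!\,v^{pk}$. So the coefficient of $\omega$ is
\[
(-1)^k\binom{p-2}{k}\binom{p-1}{k}\,s!\,k!\;v^{pk},
\]
which is not zero. Finally $D^{p-1}$ vanishes on $V$, since it raises exponents by $(p-1)^2>pk$. So the class in $\Ext^2_{\mathcal B}(\F_p,V)$ is not zero.
\end{proof}

We turn to Theorem C. Let $p\ge5$, and take $s=p-3$ and $k=1$, so that $d=2p^2-4p-2$. As $\pi_d\Sp=0$, there is $y\in\pi_dI$ with $\bar y=z_s$. Since $d\equiv2(p-3)\not\equiv0\pmod q$, Lemma \ref{lem:lift} lifts $y$ to the $p$-primary part of the finite group $W_d$. It suffices to show that $y^{s+1}\ne0$ in $TC_*(\Sp)$.

Put $f=\rho(y)=\sum\psi^i(Nz_s)$. The map $[p]$ has degree $p^p$ on the top cell of $P(p)$, and $p\beta_1=0$. So by Proposition \ref{prop:beta}, $\psi f$ is null on $P(p)$, and $f$ agrees there with $Nz_s$. It follows that $\psi f$ factors through $P/P(p)$. It also follows that $f$ factors through $P/P(p-1)$, by a map whose restriction to the bottom cell is a non-zero multiple $\gamma$ of $\beta_1$.

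Since $\rho$ and $\psi$ are ring maps and $d$ is even, Theorem A and induction give
\[
y^{s+1}=\Bigl(\sum_{i=0}^s f^i(\psi f)^{s-i}\Bigr)\cap y .
\]
Project to $P_+$, and then collapse $P$ to a point. The image of $y^{s+1}$ in $\pi_*\Sp$ is
\[
\sum_{i=0}^s\bigl\langle f^i(\psi f)^{s-i},\,z_s\bigr\rangle ,
\]
which depends only on the restrictions of these classes to $P(ps)$. The $i$th class factors through the iterated diagonal
\[
P(ps)_+\to\bigl(P/P(p-1)\bigr)^{\wedge i}\wedge\bigl(P/P(p)\bigr)^{\wedge(s-i)} .
\]
For $i<s$ the target is $(2ps+1)$-connected, so this map is null. For $i=s$ it factors through the top cell of the source and the bottom cell of the target. Its degree there is one, because $(u^p)^s=u^{ps}$. So the image of $y^{s+1}$ is $\gamma^s\alpha_1$. This is a unit multiple of $\alpha_1\beta_1^{p-3}$, which is not zero. \qed

\subsection{The first non-zero product}

To complete the proof of Theorem B, note that $2p^2-2p+2=pq+2$, and recall that the trace is injective at odd regular primes. So it is enough to prove the following, which holds for every odd $p$.

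\begin{proposition}
If $x,y\in\pi_*I$ lie in the image of $W_*\otimes\Z_p$ and $|x|+|y|\le pq+1$, then $xy=0$.
\end{proposition}

\begin{proof}
We begin with three observations.

(i) \emph{The map $x\mapsto\bar x$ is injective on $\pi_nI$ for $0\le n\le pq+1$.} Indeed, $t$ maps onto the stems in degrees $1$ to $pq+2$. For the stems $iq-1$ this follows from Lemma \ref{lem:mu}. For $\beta_1$, and hence for $\alpha_1\beta_1$, it follows from Proposition \ref{prop:beta} with $k=0$.

(ii) \emph{We have $\alpha_iX=0$ for $1\le i<p$.} For $i=1$ this holds because $\mathcal P^1u=u^p$. For $i>1$ the class $\alpha_iX$ lies in $\alpha_{i-1}\langle p,\alpha_1,X\rangle$, up to sign. The bracket is contained in $\pi_{2p}(P_+)=\Z_p\cdot X^p$, so we may induct.

(iii) \emph{A torsion class of Adams filtration at least $3$ in $\pi_{2i}(P_+)$, with $2i\le pq$, is zero.} By the Atiyah--Hirzebruch spectral sequence, the torsion in these degrees is generated by $\beta_1$ and $\beta_1X$. These classes are represented by $b_0$ and $b_0X$. Both representatives are non-zero over $\mathcal B$, since $D^{p-1}1=D^{p-1}u=0$. Neither can be hit by a differential, as there is no homology in odd degrees. So both classes have filtration exactly $2$.

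By (i) we need only show that $\ov{xy}=0$, and by (\ref{eq:bar}) we may assume that $\bar x$ and $\bar y$ are non-zero. If $|x|$ is even, then $|x|\ge q$. If $|x|=2a+1$, then either $a$ is even and positive, or $x$ is torsion and $2a\ge pq-2$. The same applies to $y$. So both degrees are at least $4$, and therefore at most $pq-3$. In particular, a factor of odd degree $2a+1$ projects to a $\Z_p$-multiple of $X^a$, with $a$ even and positive.

Suppose both degrees are odd. By Proposition \ref{prop:borel}, $\ov{xy}$ is a sum of terms $\mu X^i$ with $i\ge1$ and $\mu$ in an odd stem of degree at most $pq-3$. These vanish by (ii).

Suppose both degrees are even. The first non-zero odd stem is $q-1$, so $\bar y$ comes from a skeleton of dimension at most $|y|-q$. On that skeleton $\rho(x)$ is null, since only positive even stems of degree at most $|x|+|y|-q<pq-2$ are involved. So $\rho(x)\cap\bar y=0$, and likewise $\psi\rho(y)\cap\bar x=0$.

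In the remaining case we may assume that $|x|$ is even and that $\bar y$ is a multiple of $X^a$. By (\ref{eq:cap}), $\rho(x)\cap\bar y$ is a combination of the classes $\langle\rho(x),X^k\rangle X^{a-k}$ with $k\ge1$. Each coefficient lies in a positive even stem of degree at most $pq$, and is annihilated by $\alpha_1$ because $\alpha_1X=0$. As $\alpha_1\beta_1\ne0$, the coefficients vanish. The other term $\psi\rho(y)\cap\bar x$ of (\ref{eq:bar}) is torsion. It is a composite involving the three maps $\bar x$, $[p]:P\to P$ and $\rho(y):\Sigma^{|y|}P\to\Sp$, each of which is zero in reduced mod $p$ homology. So it vanishes by (iii).
\end{proof}

We close by noting two limits of these results. At $p=2$, Theorem A describes $TC_*(\Sp)$, but we have not shown that this ring and $K_*(\Z)$ together detect all products in $K_*(\Sp)\otimes\Z_2$. Also, the long products of Theorem C occur at larger and larger primes, and we do not decide whether $W_*\otimes\Z_p$ is nilpotent for a fixed $p$.

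\end{document}
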